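\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{}[section]
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\title{Existence of coherent systems up to the Brill-Noether bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge2$. A coherent system of type $(r,d,k)$ on $C$ consists of a vector bundle $E$ of rank $r$ and degree $d$ together with a $k$-dimensional subspace $V\subset H^0(E)$. For $\alpha>0$, it is called $\alpha$-stable if all proper subsystems $(E',V')$ satisfy
$$\frac{\deg E'+\alpha\dim V'}{\rk E'}<\frac{d+\alpha k}{r}.$$
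Write
$$l=k-d+r(g-1),\qquad \rho=r^2(g-1)+1-kl .$$
The Brill-Noether number $\rho$ is the expected dimension of the moduli space of $\alpha$-stable systems. This space is smooth of dimension $\rho$ at the points where the Petri map
$$V\otimes H^0(\omega\otimes E^*)\to H^0(\omega\otimes E\otimes E^*)$$
is injective (see \cite{BGMN}).

In rank one, linear series exist whenever $\rho\ge0$. One would like to know to what extent this remains true in higher rank; see \cite{N} for a survey. The case $k\le r$ is treated in \cite{BGMN,BGMMN}, and the case $k=r+1$ on the generic curve in \cite{BBN,FL,BN}. In rank two, with $k,l\ge2$, there is a component of the expected dimension if $\rho\ge1$ and $d$ is odd, or if $\rho\ge5$ and $d$ is even (\cite{T2}, \cite[Theorem 1.2]{CLT}).

For arbitrary $k>r$, Teixidor i Bigas \cite{T1} found a component of dimension $\rho$ for every $\alpha$ on the generic curve. Her hypothesis amounts to
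$$(\lfloor k/r\rfloor+1)\lceil l/r\rceil\le g-1,$$
which forces $\rho>l$, or to $\rho>r^2$ when $r$ divides both $k$ and $l$. These components are generically smooth \cite{CLT}, and further cases are obtained in \cite{Z}.

We show that, in each rank and outside finitely many genera, the condition $\rho\ge0$ is enough. We assume $k>r$ and the Serre dual condition $l>r$.

\begin{Thm}\label{main} {\bf Theorem}
For every $r\ge2$ there is an integer $g_0(r)$ with the following property. Let $C$ be a generic curve of genus $g\ge g_0(r)$, and let $d,k$ be any integers with $k>r$, $l>r$ and $\rho\ge0$. Then $C$ carries a stable bundle $E$ of rank $r$ and degree $d$, with $h^0(E)=k$ and injective Petri map, such that $(E,H^0(E))$ is $\alpha$-stable for all $\alpha>0$.

In particular, for every $\alpha>0$ the moduli space of coherent systems of type $(r,d,k)$ is non-empty and has a generically smooth component of dimension $\rho$.
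\end{Thm}

In most cases we can give an explicit bound on the genus.

\begin{Thm}\label{explicit} {\bf Theorem}
Let $k,l>r\ge2$ and $h=\gcd(r,k)$. The conclusion of \ref{main} holds under each of the following conditions:
\begin{align*}
(*)&\quad g\ge5k,\quad \rho\ge0,\quad h=1;\\
(**)&\quad g>3k,\quad \rho\ge 1+h^2r/k;\\
(*{*}*)&\quad g>3k,\quad \rho\ge2,\quad \gcd(k/h,g-1)>1.
\end{align*}
The same is true with $l$ and $\gcd(r,l)$ in place of $k$ and $h$.
\end{Thm}

If $g\ge25r^2$ and $\rho\ge0$, then $g\ge5\min(k,l)$. So the genus conditions in \ref{explicit} then hold automatically for the smaller of $k$ and $l$.

\begin{Thm} {\bf Remark}
A hypothesis on the genus is necessary, and the one in $(*)$ is optimal up to the constant. For $g\ge3$ take $r=2g+1$, $k=2g+3$, $d=4g$. Then $h=1$, $l>r$ and $\rho=2g-6\ge0$. By \cite{M}, a stable bundle of slope strictly between $1$ and $2$ has at most $r+(d-r)/g$ independent sections, and here this number is less than $k$. As $r$ and $d$ are coprime, the moduli space is empty for small $\alpha$.

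The example also shows that $g_0(r)>(r-1)/2$ for odd $r\ge7$. We do not determine the best value of $g_0(r)$, and we make no claim about $\rho<0$.
\end{Thm}

\section{Background on reducible curves}

Nodal curves will be connected, with smooth components. The rank $r$ is fixed. For a vector space $W$, we denote by $W[y]_{<r}$ the polynomials of degree less than $r$ with coefficients in $W$.

\begin{Thm} {\bf Definition}
A $w$-dimensional space $W$ of sections of a rank $r$ bundle $E$ is balanced if there are smooth points $p_1,\dots,p_w$ and distinct $y_1,\dots,y_w\in\C$ such that the map
$$W[y]_{<r}\to\bigoplus E_{p_i},\qquad f\mapsto \big(f(y_i)(p_i)\big)_i$$
is bijective. A bundle $E$ of rank $r$ on a nodal curve is good if

a) the Petri map of $(E,H^0(E))$ is injective;

b) $H^0(E)$ and $H^0(\omega\otimes E^*)$ are balanced;

c) $E$ is semistable on each component, and no subbundle of rank $0<r'<r$ has the same slope as $E$ on every component.

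The triple $(g,k,l)$ is good if some nodal curve of genus $g$ carries a good bundle with $h^0=k$ and $h^1=l$.
\end{Thm}

\begin{Thm}\label{smooth} {\bf Lemma}
A good bundle deforms to a good bundle with the same $h^0$ and $h^1$ on the generic smooth curve. Hence the conclusion of \ref{main} holds for every good triple with $g\ge2$.
\end{Thm}

\begin{proof}
In the deformation space of the curve and the bundle, the locus $h^0=k$ is defined by $kl$ equations. By a), their differentials along $H^1(\End E)$ are independent. So this locus is smooth over the deformation space of the curve. Conditions a) and b) are open on it.

Stability follows as in \cite{T3}. Suppose that the generic fiber of a smoothing has a subbundle of rank $r'$ and slope at least that of $E$. Its limit is a subsheaf $E'\subset E$ with $\chi(E')\ge\frac{r'}r\chi(E)$. Let $E'_j$ be the subbundle that it generates on the $j$-th component. Then
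$$\chi(E')\le\sum_j\chi(E'_j)-\sum_{\text{nodes }x}\dim(E'_{i,x}+E'_{j,x})\le\frac{r'}r\chi(E),$$
where $i,j$ in the second sum label the branches at $x$. Equality would contradict c).

Finally, let $E$ be good on a smooth curve and let $E'$ be a subbundle. By b), $r\,h^0(E')\le k\rk E'$. As in \cite{T1}, this inequality and the stability of $E$ give $\alpha$-stability for all $\alpha>0$.
\end{proof}

\begin{Thm}\label{glue} {\bf Lemma}
Let $C=C_1\cup D$ with $D$ smooth, and let $\Gamma=C_1\cap D$. Let $E$ be a bundle on $C$ and $F=E|_D(-\Gamma)$. Assume that $H^0(F)=0$ and that every element of $V=H^0(E|_{C_1})$ extends to $C$. Then $H^0(E)=V$. Moreover:

(i) if $E|_{C_1}$ satisfies b) and $H^0(\omega_D\otimes F^*)$ is balanced, then $E$ satisfies b);

(ii) if $E|_{C_1}$ satisfies a) and $\Hom(F,\omega_D\otimes S)=0$, where $S=\ker(V\otimes\cO_D\to E|_D)$, then $E$ satisfies a).
\end{Thm}

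\begin{proof}
From $0\to F\to E\to E|_{C_1}\to0$ we get $H^0(E)=V$ and, by duality,
$$0\to H^0(\omega_{C_1}\otimes E^*)\to H^0(\omega_C\otimes E^*)\to H^0(\omega_D\otimes F^*)\to0 .$$
For (i), use the points on $C_1$ and on $D$ that work for the two outer terms, moved slightly if necessary. In both (i) and (ii), an element of the kernel of the map in question restricts to zero on $D$. So it comes from the first term, and then it vanishes by the hypothesis on $C_1$.
\end{proof}

Fix $V$ of dimension $k>r$ and put $s=k-r$. Let $G$ be the Grassmannian of $s$-dimensional subspaces of $V$, with tangent bundle $T$. If $V$ generates $E$, we get a map $f:C\to G$, and the kernel of the Petri map is dual to $H^1(f^*T)$.

A \emph{block} is a collection of $k$ pairs $(M_i,y_i)\in G\times\C$, with distinct $y_i$, such that the evaluation $V[y]_{<r}\to\bigoplus V/M_i$ is bijective. It determines a unique monic $\Lambda\in\End(V)[y]$ of degree $r$ with $\Lambda(y_i)V\subset M_i$. By division, the columns of $\Lambda$ are a basis of the module $\{f\in V[y]: f(y_i)\in M_i\text{ for all }i\}$. Therefore
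$$\Lambda(y_i)V=M_i,\qquad\det\Lambda=\prod(y-y_i)^r.$$

Call $M\in G$ \emph{transverse} to the block if $M\cap\ker\Lambda(y_i)=0$ for all $i$. Then $y\mapsto\Lambda(y)M$ maps $R=\PP^1$ to $G$, sending $\infty$ to $M$ and $y_i$ to $M_i$. The tautological subbundle on $R$ is $\cO(-r)^s$. The polynomial matrix $\prod(y-y_i)\Lambda^{-1}$ has degree $s$ and embeds the tautological quotient in $(V/M)\otimes\cO(s)$. The degrees agree, so the quotient is $\cO(s)^r$, and
\begin{equation}\label{TR}
T|_R=\cO(k)^{rs}.
\end{equation}

Suppose that $V=H^0(E)$ is balanced on a smooth curve, and write $M_p=\ker(V\to E_p)$. Take $k+1$ generic pairs $(p_i,y_i)$, $0\le i\le k$, and move $y_0$ to $\infty$ by a change of coordinate. Any $k$ of them satisfy the bijectivity condition, where the value at $\infty$ means the coefficient of $y^{r-1}$. Then $M_{p_0}$ is transverse to the block formed by the others. Indeed, if $0\ne v\in M_{p_0}\cap\ker\Lambda(y_i)$, the polynomial $\Lambda(y)v/(y-y_i)$ contradicts the condition for the $k$ pairs other than the $i$-th.

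\begin{Thm}\label{moves} {\bf Lemma}
If $(g,k,l)$ is good and $k>r$, then so are
$$(g,l,k),\qquad(g+1,k,l),\qquad(g+k,k,l+r^2).$$
The first and last of these have the same $\rho$ as $(g,k,l)$.
\end{Thm}

\begin{proof}
Start with a good bundle on a smooth curve. The first triple comes from Serre duality. For the second, attach an elliptic curve at one point, and take for $F$ a sum of non-trivial line bundles of degree zero. For the third, attach the curve $R$ above at $p_0,\dots,p_k$. In this case $F=\cO(-r-1)^r$ and $S=\cO(-r)^s$. The space $H^0(\cO(r-1)^r)$ is balanced, because $r^2$ generic points impose independent conditions on forms of bidegree $(r-1,r-1)$. In both cases \ref{glue} gives a) and b), and c) is clear.
\end{proof}

We recall some facts about elliptic curves (\cite{A}, \cite[Chapter 14]{P}). A semistable bundle is stable if and only if its rank and degree are coprime. It is then determined by its rank and determinant, so all stable bundles of given rank and non-zero degree are translates of each other. A generic bundle is a sum of pairwise non-isomorphic stable bundles of equal slope. If $B$ is stable of rank $w$, then $B\otimes B^*$ is the sum of the line bundles $L$ with $L^w=\cO$. There is an autoequivalence of the derived category taking the stable bundles of a given slope to skyscraper sheaves, and autoequivalences preserve semistability up to shift.

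\begin{Thm}\label{FM} {\bf Lemma}
Let $B_1,\dots,B_c$ be pairwise non-isomorphic stable bundles of equal slope on an elliptic curve. Let $F$ be a generic bundle with $\chi(B_1,F)\ge j\ge1$. Then a generic map $\phi:\bigoplus B_i^{\oplus j}\to F$ is either injective, or surjective with semistable kernel.
\end{Thm}

\begin{proof}
Transform the $B_i$ into skyscrapers $\C_{x_i}$ at distinct points. Then $F$ becomes $F'[1]$, with $F'$ a generic bundle of rank $\chi(B_1,F)$. The cone of $\phi$ becomes $F''[1]$, where $F''$ is a generic extension of $\bigoplus\C_{x_i}^j$ by $F'$. As $j\le\rk F'$, this is a generic elementary transformation of a generic bundle, so it is semistable. Hence the cone of $\phi$ is a shift of a semistable sheaf.
\end{proof}

\section{Sketch of the proof}

By \ref{smooth}, we only need to construct good bundles on nodal curves. Instead of the chains of elliptic curves of \cite{T1}, we use components that meet in many points. For line bundles, degenerations of this kind appear in \cite{S,L,FL}. The curve $R$ is the analogue of the multisecant rational normal curves of \cite{S,L}.

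For \ref{explicit} we glue two elliptic curves $X$ and $Y$ at $g-1$ points. The gluings for which all $k$ sections on $X$ extend are given by the maps $\phi:\Psi\to F$ between two bundles on $Y$ with $\chi(\Psi,F)=\rho-1$. The difficulty is to make the gluing invertible at the nodes. By monodromy it will be enough to do so at one node. We achieve this by degenerating $X$ to a polygon preserved by a torus and applying the matroid intersection theorem.

For \ref{main} we start from a curve in $G$ with large $\rho$. We attach copies of $R$, which leave its first order deformations unchanged, until these deformations take generic values at many prescribed points. An elliptic curve through those points then lowers $\rho$ by the desired amount. This settles each fixed $k$ in large genus, and \ref{moves} makes the bound independent of $k$.

\section{Bundles on two elliptic curves}

In this section $r=1$ is allowed. Fix a very general elliptic curve $Y$. Given $M_1,\dots,M_n\in G$ and distinct points $q_1,\dots,q_n\in Y$, put $\Gamma=\sum q_i$ and
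$$\Psi=\ker\Big(V\otimes\cO_Y\to\bigoplus (V/M_i)_{q_i}\Big),\qquad K_i=\ker(\Psi_{q_i}\to V).$$
The bundle $\Psi$ has rank $k$ and degree $-nr$. The inclusion $V\otimes\cO(-\Gamma)\subset\Psi$ identifies $V/M_i$ with $K_i$. A map $\phi$ from $\Psi$ to a bundle $F$ of rank $r$ is \emph{regular at $q_i$} if $K_i\to F_{q_i}$ is bijective.

Let $A$ be semistable of rank $r$ and degree $k$ on an elliptic curve $X$. Identify $V$ with $H^0(A)$ and take $M_i=M_{p_i}$ for distinct $p_i\in X$. Suppose that $F$ is semistable of degree $-l<0$ and that $\phi$ is regular at all the $q_i$. Then $V\otimes\cO_Y\subset\Psi(\Gamma)\to F(\Gamma)$ induces isomorphisms $A_{p_i}\to F(\Gamma)_{q_i}$. They glue $A$ and $F(\Gamma)$ to a bundle $E_\phi$ on a curve $X\cup Y$ of genus $g=n+1$. By \ref{glue}, $h^0(E_\phi)=k$ and $h^1(E_\phi)=l$. Note that
$$\chi(\Psi,F)=nr^2-kl=\rho-1 .$$

Let $\Omega_n\subset G^n$ be the closure of the set of tuples $(M_{p_i})$, as $X$, $A$, the identification and the points vary. It is irreducible and invariant under permutations.

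\subsection*{The polygon}
Choose a basis $e_a$ of $V$, with coordinates $x_a$, $a\in\Z/k$. For $J\subset\Z/k$ let $V_J=\langle e_a:a\in J\rangle$. Put $I_t=\{t,\dots,t+r-1\}$ and
$$P_t=\{x_a=0\text{ for }a\in I_t\},$$
$$P_t(c)=\{x_{t+1}=\dots=x_{t+r-1}=0,\ x_{t+r}=cx_t\}.$$
As $c$ runs through $\PP^1$, the \emph{side} $P_t(c)$ joins the \emph{vertices} $P_t=P_t(\infty)$ and $P_{t+1}=P_t(0)$. The diagonal torus preserves each side. We obtain a cycle $X_0$ of $k$ rational curves mapping to $G$, with tautological quotient $A_0$ of degree $k$.

The $P_t$ span $V$, so $\Hom(A_0,\cO)=0$ and $H^1(A_0)=0$. They have zero intersection, so $V=H^0(A_0)$. Smoothing $(X_0,A_0)$ shows that every $n$-tuple of points of the polygon lies in $\Omega_n$.

The $k$ vertices, with any distinct $y_t$, form a block, because each coordinate is required to vanish at exactly $r$ points. As $k>r$ was arbitrary, it follows that a generic bundle of rank $r$ and degree greater than $r$ on a very general elliptic curve has a balanced space of sections.

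\subsection*{Collisions}
Let $z$ be a local coordinate at $q\in Y$. Place some of the $q_i$ at $z=\epsilon y_i$, and let $\Psi'$ be the bundle defined by the remaining points, assumed distinct from $q$. Consider the module $\{f\in V[y]:f(y_i)\in M_i\}$ defined by the moving points. Suppose that it has a basis $f_1,\dots,f_k$ whose degrees $\delta_j$ differ by at most one and whose leading coefficients $v_j$ are a basis of $V$.

The vectors $\epsilon^{\delta_j}f_j(z/\epsilon)$ are polynomial in $z$ and $\epsilon$. They form a local frame of $\Psi$ for $\epsilon\ne0$ and equal $z^{\delta_j}v_j$ for $\epsilon=0$. So the family of bundles $\Psi$ extends to $\epsilon=0$. The hypothesis says that a bundle on $\PP^1$ has generic splitting type, so the $M_i$ may also be allowed to vary slightly. We use two cases.

(C1) The moving points form a block. The limit is $\Psi'(-rq)$, and $K_i$ tends to $z^r\ker\Lambda(y_i)$.

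(C2) The degrees are $b,\dots,b,b+1$. Let $0\ne\xi\in V^*$ vanish on $v_1,\dots,v_{k-1}$. The limit is $\ker(\xi:\Psi'\to\C_q)\otimes\cO(-bq)$.

\subsection*{The standard configuration}
Let $m\ge k$ and let $w$ be the denominator of $\mu=-mr/k$. First take $\lceil tm/k\rceil-\lceil(t-1)m/k\rceil$ of the subspaces $M_i$ equal to $P_t$, for each $t$. Then $\Psi=\bigoplus N_ae_a$, where the $N_a$ are line bundles with
$$\deg N_a=\mu+\theta_{a-r}-\theta_a,\qquad\theta_a=\lceil am/k\rceil-am/k .$$
Since $\theta_{a+r}\equiv\theta_a+\mu\pmod 1$, the \emph{chains} $J=(a+r,a+2r,\dots,a+wr)$ with $\theta_a<1/w$ partition $\Z/k$. In each chain, the first $j$ degrees add up to $\lfloor j\mu\rfloor$.

Now, whenever $t$ and $t+r$ are consecutive in a chain, replace one of the subspaces $P_t$ by $P_t(1)$, and call the corresponding $q_i$ a \emph{link}. The result is the standard configuration of $m$ points. For it $\Psi=\bigoplus\Psi_J$. Each $\Psi_J$ is filtered by the initial segments of $J$, with quotients $N_a$. At a link, $x_t$ may have a simple pole as a section of $N_t$, with polar part prescribed by the value of $x_{t+r}$. Up to isomorphism, $\Psi_J$ depends only on its links and on the $N_a$, $a\in J$.

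\begin{Thm}\label{chain} {\bf Lemma}
For the standard configuration of $m\ge2k$ points and generic $q_i$, each $\Psi_J$ is stable. The $\Psi_J$ are pairwise non-isomorphic if $\gcd(k/h,m)>1$. Otherwise there are $h$ of them, all isomorphic.
\end{Thm}

\begin{proof}
A function on $\Z/k$ with sum zero on every $I_t$ is constant on the classes modulo $h$ and has total sum zero. Each chain lies in one class, so the functions $t\mapsto|I_t\cap\{a\}|$, $a\in J$, are linearly independent. As $m\ge2k$, every vertex still carries a point which is not a link. By moving these points we can make the $N_a$, $a\in J$, generic while the links stay fixed.

We show by induction on $w$ that a chain of generic line bundles with partial degrees $\lfloor j\mu\rfloor$ is stable. For $w>1$ choose $0<w_1<w$ such that $w_1\mu$ has fractional part $1/w$. The triangle with vertices $(0,0)$, $(w_1,\lfloor w_1\mu\rfloor)$, $(w,w\mu)$ has no other lattice points. Hence cutting the chain after $w_1$ terms gives two chains of the same kind, and an exact sequence
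$$0\to\Psi_1\to\Psi_J\to\Psi_2\to0$$
with $\Psi_1,\Psi_2$ stable and $H=\Psi_2^*\otimes\Psi_1$ semistable of degree $-1$.

The Harder-Narasimhan polygon of $\Psi_J$ lies below that of $\Psi_1\oplus\Psi_2$. So if $\Psi_J$ is not stable, it has a stable subbundle with the rank and degree of $\Psi_2$, and this subbundle splits the sequence. The sequence has a meromorphic splitting given by the coordinates, with one simple pole at the link that was cut. Its polar part defines an elementary transformation $H\subset H'$, and the sequence splits only if $H^0(H')\ne0$. Non-zero subbundles of $H$ have negative degree, so $H'$ is semistable of degree zero. Twisting all the $N_a$ of the second chain by $L\in\Pic^0Y$ replaces $H'$ by $H'\otimes L^{-1}$, which has no sections for generic $L$. This proves stability.

A point placed originally at $P_t$ appears in $\det\Psi_J$ with multiplicity $-|I_t\cap J|$. If $\gcd(k/h,m)=1$, the chains are the classes modulo $h$, and these multiplicities all equal $-r/h$. Otherwise the chains are proper subsets of the classes, and the first sentence of the proof shows that their determinants are distinct.
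\end{proof}

Call $M\in G$ \emph{spread} if the image of $V_J$ in $V/M$ has dimension at least $r|J|/k$ for every subset $J\subset\Z/k$.

\begin{Thm}\label{spread} {\bf Lemma}
Let $\Psi$ be as in \ref{chain}. Consider bundles $F$ of rank $r$ and fixed degree with $\chi=\chi(\Psi,F)>0$. If $\gcd(k/h,m)=1$, assume also that $\chi\ge h^2r/k$. Then for generic $q\in Y$ and generic $(F,\phi)$, the map $\phi_q:V\to F_q$ is onto and its kernel is spread.
\end{Thm}

\begin{proof}
The pairs $(F,\phi)$ with $F$ semistable form an irreducible family. For a subspace $U\subset V=\Psi_q$, let $\delta(U)$ be the generic value of $\frac rk\dim U-\dim\phi_q(U)$. It suffices to prove that $\delta\le0$. We have
$$\delta(U+U')+\delta(U\cap U')\ge\delta(U)+\delta(U'),$$
so there is a unique largest subspace $U_0$ at which $\delta$ is maximal.

Any isomorphism $\Psi\cong\Psi\otimes L$ with $L\in\Pic^0Y$ permutes the pairs $(F,\phi)$, so it preserves $U_0$. By the description of $B\otimes B^*$, these isomorphisms span the endomorphisms of the fiber of each isotypic summand of $\Psi$. Hence $U_0$ is the fiber of a sum of isotypic summands. There are finitely many such sums, so for generic $q$ the rank of $\phi_q$ on $U_0$ is the rank of the generic map from the corresponding sum to $F$.

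If the $\Psi_J$ are distinct, this rank is $\min(r,\dim U_0)$ by \ref{FM}, so $\delta(U_0)\le0$. Otherwise $\Psi=B^{\oplus h}$ and $U_0$ is $0$ or $V$. Apply \ref{FM} with $j=\min(h,\chi/h)$. As $jk/h\ge r$, the generic $\phi$ has rank $r$, and $\delta(U_0)=0$.
\end{proof}

\begin{Thm}\label{torus} {\bf Lemma}
If $M$ is spread, there is a block $(M_t,y_t)_{0\le t<k}$ on the polygon with $M\cap\ker\Lambda(y_0)=0$.
\end{Thm}

\begin{proof}
Take $M_t$ generic on the $t$-th side. This gives a block, since it specializes to the vertices. The space $K=\ker\Lambda(y_0)$ consists of the coefficients of $y^{r-1}$ in those $f\in V[y]_{<r}$ with $f(y_t)\in M_t$ for all $t\ne0$.

For $1\le j\le k$, specialize $M_t$ to $P_t$ if $0<t<j$ and to $P_{t+1}$ if $j\le t<k$. The conditions on $f$ remain independent and $K$ becomes $V_{I_j}$. So the generic $K$ projects isomorphically to every $V_{I_j}$. Its projection to any $V_J$ therefore has rank at least $\max_j|J\cap I_j|\ge r|J|/k$.

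By Edmonds' theorem \cite{E}, two matroids on the same set, with rank functions $r_1,r_2$, have a common independent set of size $\min_J(r_1(J)+r_2(J^c))$. Apply it to the vectors $x_a|_K\in K^*$ and $e_a\in V/M$. We obtain $J$ with $|J|=r$ such that $K\to V_J$ and $V_J\to V/M$ are both bijective. By the Cauchy-Binet formula, the determinant of
$$K\xrightarrow{\ \mathrm{diag}(t_a)\ }V\longrightarrow V/M$$
contains the monomial $\prod_{a\in J}t_a$ with non-zero coefficient. So a generic translate of the block under the torus has the required property.
\end{proof}

\section{Proof of Theorem \ref{explicit}}

By \ref{smooth} and \ref{moves}, it suffices to show that $(g,k,l)$ is good under each of the three conditions. Put $n=g-1$.

\subsection*{The case $\rho\ge2$}
Here $(*)$ implies $(**)$, so assume $(**)$ or $(*{*}*)$. Let $\Psi'$ be given by the standard configuration of $n-k\ge2k$ points. Let $F'$ be generic of rank $r$ and degree $r^2-l$, so that $\chi(\Psi',F')=\rho-1$. Choose $q$ and $\phi':\Psi'\to F'$ by \ref{spread}. Apply \ref{torus} to $\ker\phi'_q$, and let the resulting block collide at $q$.

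Put $F=F'(-rq)$. Since $\Ext^1(\Psi'(-rq),F)=0$, the map $\phi'$ deforms to $\phi:\Psi\to F$ for small $\epsilon\ne0$, and $\Ext^1(\Psi,F)=0$. By (C1), $\phi$ is regular at one of the points.

For this $F$, the triples $((M_i),(q_i),\phi)$ with $(M_i)\in\Omega_n$ and $\Ext^1(\Psi,F)=0$ form an irreducible variety, on which the symmetric group acts. Regularity at $q_i$ is an open condition, non-empty for one $i$ and hence for all $i$. So a generic triple is regular at all the points and comes from a generic $(X,A,(p_i))$.

The bundle $E_\phi$ satisfies a) and b) by \ref{glue}, since $S\subset\Psi$ and $\Hom(F,\Psi)=\Ext^1(\Psi,F)^*=0$. A subbundle violating c) would give direct summands $A_1\subset A$ and $F_1\subset F$ whose fibers match at the nodes. There are finitely many pairs of summands. If the fibers match, the sections of $A_1$ induce sections of $(F/F_1)(\Gamma)$ that vanish on $\Gamma$, and these are zero. So $\phi$ induces the zero map from the summand of $\Psi$ defined by $A_1$ to $F/F_1$. But $\chi$ is positive for this pair of bundles, so this does not happen for generic $\phi$. Hence $E_\phi$ is good.

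\begin{Thm}\label{generated} {\bf Remark}
If $\rho>h^2$, then \ref{FM} applies to the whole of $\Psi'$. So $\phi'$, and hence the generic $\phi$, is surjective with semistable kernel. Then $E_\phi$ is generated by its sections and $T|_Y(-\Gamma)=(\ker\phi)^*\otimes F$ is semistable of degree $\rho-1$. Also $H^1(T|_X)=0$, as $T|_X$ is a quotient of $V^*\otimes A$.
\end{Thm}

\subsection*{The case $\rho=1$}
Here $h=1$ and $kl=nr^2$, so $k$ divides $n$. A stable bundle of degree $k$ on a very general elliptic curve shows that $(1,k,0)$ is good. Apply the last operation of \ref{moves} $n/k$ times.

\subsection*{The case $\rho=0$}
Now $kl=nr^2+1$, so $k$ is prime to $nr$. We shall construct a map $f:X\cup Y\to G$ of degree $d$, and of degree $k$ on $X$, such that $H^1(f^*T)=0$ and both tautological bundles are stable on both components. The tautological quotient is then good, by \ref{glue}(i). These requirements and the number $\rho=kd-rsn-k^2+1$ are symmetric in $r$ and $s$. As $k\ge3$, we may assume $s\ge2$, provided that we allow $r=1$.

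\medskip
\emph{Step 1: realizing (C2).} Choose $k\le m<2k$ with $mr=bk+1$, and place the standard configuration of $m$ points at distinct $y_i\in\C$. It has a single chain $(a_1,\dots,a_k)$, with degrees $-b-1,-b,\dots,-b$. On $\PP^1$ the filtration splits, so we are in case (C2).

All coordinates $\xi_a=\xi(e_a)$ are non-zero. Otherwise the module contains a polynomial of degree $b$ with leading coefficient $e_{a_j}$ for some $j$. Its other coordinates have degree less than $b$. Working inwards from the two ends of the chain, each of them has $b$ zeros and so vanishes. Then the coordinate $a_j$ has $b+1$ zeros, which is absurd.

Using the torus and the cyclic shift of coordinates, we can thus realize any $\xi$ with non-zero coordinates, with the chain starting at any index we like.

\medskip
\emph{Step 2: a degenerate solution.} Let $\Psi^+$ be given by the standard configuration of $n-m-k\ge2k$ points. Let $F^+$ be generic of rank $r$ and degree $r^2+br+1-l$, so that $\chi(\Psi^+,F^+)=s-1>0$. Fix generic points $q,q'$. By \ref{FM} and \ref{spread}, a generic $\phi^+:\Psi^+\to F^+$ is onto, and its kernel $S^+$ is semistable with spread fibers at $q$ and $q'$.

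Choose a generic linear form $\eta$ on $F^+_q$, and put
$$F^-=\ker(\eta:F^+\to\C_q),\qquad\xi=\eta\circ\phi^+_q.$$
Then $F^-$ is semistable and all $\xi_a$ are non-zero. Let $m$ points realizing $\xi$ collide at $q$, and let a block given by \ref{torus} for $S^+_{q'}$ collide at $q'$. The limit bundle lies in an exact sequence
\begin{equation}\label{seq}
0\to S\to\Psi\xrightarrow{\phi}F\to0,
\end{equation}
where $S$ and $F$ are the twists of $S^+$ and $F^-$ by $\cO(-bq-rq')$. Here $\deg F=-l$ and $\chi(S,F)=-1$. So $S$ and $F$ are stable, $\Hom(S,F)=0$ and $\Ext^1(S,F)=\C$. In any family of deformations of $\Psi$, the locus where \eqref{seq} persists is therefore defined by one equation. Its differential is the obstruction map $o$ to $\Ext^1(S,F)$.

Let $\partial$ be the vector field on $X_0$ equal to $c\,\partial/\partial c$ on each side, and move all the $M_i$ along $\partial$. We claim that $o(\partial)\ne0$ for a suitable starting index in Step 1.

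The variation of $\Psi^+$ contributes a term $o^+$ independent of that index, and the block contributes nothing. A variation $\dot\xi$ is unobstructed exactly when its restriction to $S^+_q$ lies in the image of $\Hom(S^+,F^+)$, a space of dimension $s-1$. So it contributes $\dot\xi(v)$, for some fixed $0\ne v\in S_q^+$. On the $m$ points of Step 1, the flow of $\partial$ agrees with the action of the diagonal matrices $x_{a_j}\mapsto e^{ju}x_{a_j}$. Hence
$$o(\partial)=o^+-\sum_j j\,\xi_{a_j}v_{a_j}.$$
Since $\xi(v)=0$, starting the chain at $a_2$ instead of $a_1$ changes this by $-k\,\xi_{a_1}v_{a_1}$. This is non-zero for some $a_1$, which proves the claim.

\medskip
\emph{Step 3: smoothing the polygon.} Take a generic smoothing $(X_\tau,A_\tau)$ of $(X_0,A_0)$. After a base change, choose sections $p_i(\tau)$ through our points, and put $\epsilon=\tau$. The field $\partial$ generates $\omega_{X_0}^{-1}$, so it extends to the family as a vector field along the fibers. Moving the points by its flow for time $u$ gives a family of bundles $\Psi_{\tau,u}$. By Step 2, the sequence \eqref{seq} persists along a curve $u=u(\tau)$. For small $\tau\ne0$ we have:
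\begin{itemize}
\item[($\dagger$)] there is a sequence \eqref{seq} with $S,F$ stable; simultaneous translation of the $p_i$ has non-zero obstruction; and $\phi$ is regular at one point, say $q_n$.
\end{itemize}
Fix a very general small $\tau$, so that $X=X_\tau$ is very general and not isogenous to $Y$. By the implicit function theorem, all nearby $(p_i,q_i)$ satisfy ($\dagger$) for some translate of $A_\tau$. Let $\mathbb K$ be the function field of $(X\times Y)^n$. Then the generic point satisfies ($\dagger$) for some stable bundle $A_1$ over $\overline{\mathbb K}$. We identify stable bundles of rank $r$ and degree $k$ with their determinants in $\Pic^kX$.

\medskip
\emph{Step 4: regularity at all the points.} For generic $(p_i,q_i)$, at most $n$ stable bundles $A$ make $\Psi$ unstable. Indeed, fix one $A$; then $\Psi$ is stable by \ref{chain}. Take a stable $B$ with the rank and degree of $\Psi$ but a different determinant. The space $\Hom(B,\Psi)$ is the kernel of the square matrix
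$$V\otimes H^0(B^*)\to\bigoplus A_{p_i}\otimes B^*_{q_i},$$
and it is non-zero whenever $\Psi$ is unstable. If all the $p_i$ are translated by $x\in X$, the determinant becomes a non-zero section of a line bundle of degree $nk^2$ on $X$. Each stable bundle is the translate of $A$ by exactly $k^2$ values of $x$, and the bound follows.

The group $\mathrm{Gal}(\overline{\mathbb K}/\mathbb K^{\mathfrak S_n})$ permutes these bundles. Let $\Sigma\subset\mathfrak S_n$ be the image of the stabilizer of $A_1$. The sequence \eqref{seq} is the Harder-Narasimhan filtration, so the set of points where $\phi$ is regular is invariant under $\Sigma$. It suffices to show that $\Sigma$ is transitive.

If it is not, its index is at least $n$. The stabilizer has index at most $n$, so it must contain $\mathrm{Gal}(\overline{\mathbb K}/\mathbb K)$. Then $A_1$ is a rational map $(X\times Y)^n\to\Pic^kX$, hence a morphism. It is a sum of morphisms from the factors, and it is independent of the $q_i$ because $X$ and $Y$ are not isogenous. So for generic $p_i$, the bundle $\Psi$ defined by $A_1$ is unstable for all $q_i$, and so are its limits.

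To reach a contradiction, we find $k$ of the $p_i$ that form a block, such that the other $n-k$ are generic with respect to $A_1$. By (C1) and \ref{chain}, letting the block collide then gives a stable limit. If $A_1$ depends on two of the $p_i$, put one of them among the $k$ points and the other outside. Each of the two groups is then generic with respect to $A_1$, as required.

Otherwise $A_1$ depends on at most one point, say $p_1$, which we put among the $k$ points. It remains to see that, for a stable $A$, every $p_1\in X$ is completed to a block by generic $p_2,\dots,p_k$ and $y_i$. As a function of $p_1$, the determinant of $V[y]_{<r}\to\bigoplus A_{p_i}$ is a section of $\det A$. So there are at most $k$ exceptional points $p_1$. Their set is invariant under the $k^2$ translations that preserve $A$, so it is empty.

\medskip
\emph{Step 5: conclusion.} The bundle $E_\phi$ is now defined and gives $f:X\cup Y\to G$. The tautological bundles on $Y$ are $S$ and $F(\Gamma)$. On $X$ they are $A_1$ and the kernel of its evaluation map, which is stable by \ref{FM}. We have $H^1(T|_X)=0$, and an exact sequence
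$$H^0(T|_X)\to H^1(T|_Y(-\Gamma))=\Ext^1(S,F)\to H^1(f^*T)\to0 .$$
If the section of $T|_X$ given by translation mapped to zero, it would extend to $X\cup Y$. Then $S\subset V\otimes\cO_Y$ would have a first order deformation with fibers the translated $M_{p_i}$, and so it would deform inside $\Psi$. This contradicts ($\dagger$). Hence $H^1(f^*T)=0$, and \ref{explicit} is proved.

\section{Proof of Theorem \ref{main}}

\begin{Thm}\label{class} {\bf Proposition}
Let $k>r$, $\rho\ge0$ and $g$ be integers with $r^2(g-1)+1\equiv\rho\pmod k$. Then there is a good triple $(g^*,k,l^*)$ with Brill-Noether number $\rho$ and $g^*\equiv g\pmod k$.
\end{Thm}

\begin{proof}
\emph{Step 1: the initial curve.} Apply the case $(**)$ with $l=r+1$ and a genus $g'>3k$ so large that the Brill-Noether number $\rho'$ exceeds $\rho+k^3rs+1$. By \ref{generated}, $H^1(T(-D))=0$ on $X\cup Y$ for a divisor $D$ of $k^3$ generic points of $Y$. By \ref{smooth}, we get a map $f:C_0\to G$ from a smooth curve, given by a good bundle, with the same vanishing. Because of this vanishing we may deform $f$ so that the $k^3$ points have generic images.

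Let $\mathfrak g=\mathfrak{pgl}(V)$. No non-zero element of $\mathfrak g$ vanishes at $k^3$ generic points of $G$. So $H^0(f^*T)=\mathfrak g\oplus H$, where $\dim H=\rho'$ by Riemann-Roch. Put
$$\widetilde G=\{(M,\lambda):M\in G,\ \lambda\in\Hom(H,T_M)\},\qquad\mathcal G=PGL(V)\ltimes\Hom(H,\mathfrak g).$$
The group $\mathcal G$ acts transitively on $\widetilde G$ by $(a,c)(M,\lambda)=(aM,\,a\lambda+c|_{aM})$.

Let $\beta=(f(p_i),y_i)$ be a block on $C_0$, and let $y$ be distinct from the $y_i$. A section $\sigma$ of $f^*T$ moves the block, and so gives a first order variation $\dot\Lambda_\sigma$ of $\Lambda$. Define
$$\gamma(\beta,y)=\big(\Lambda(y),\ \sigma\mapsto\dot\Lambda_\sigma(y)\Lambda(y)^{-1}\big)\in\mathcal G .$$
This tends to $1$ as $y\to\infty$.

\medskip
\emph{Step 2: the $\gamma(\beta,y)$ generate a dense subgroup.} Let $\mathcal G'$ be the closure of the subgroup that they generate. The Lie algebra of its image in $PGL(V)$ contains $\frac{d\Lambda}{dy}\Lambda^{-1}$ for every block on $C_0$. For any block in $G$ and generic $y$, this element is non-zero in $\mathfrak g$, so $k^2$ suitable conjugates of it span $\mathfrak g$. Hence $k^2$ generic blocks give a spanning set. As $C_0$ passes through $k^3$ generic points, $\mathcal G'\to PGL(V)$ is onto.

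Its kernel is a linear subspace of $\Hom(H,\mathfrak g)$ invariant under $PGL(V)$, so it equals $\Hom(H/H_1,\mathfrak g)$ for some $H_1\subset H$. Let $\sigma\in H_1$. Then $(a,c)\mapsto c(\sigma)$ descends to an algebraic cocycle on the reductive group $PGL(V)$. So it has the form $\theta-a\theta a^{-1}$ with $\theta\in\mathfrak g$. On the other hand, $\dot\Lambda_\theta\Lambda^{-1}=\theta-\Lambda\theta\Lambda^{-1}$.

Thus $\dot\Lambda_{\sigma-\theta}\Lambda^{-1}$ is scalar for every block on $C_0$. Its trace is zero because $\det\Lambda$ depends only on the $y_i$. So $\dot\Lambda_{\sigma-\theta}=0$. As $f(p_i)$ is the image of $\Lambda(y_i)$, the section $\sigma-\theta$ vanishes at the $p_i$, which may be taken generic. Hence $\sigma\in H\cap\mathfrak g=0$. This shows that $\mathcal G'=\mathcal G$.

\medskip
\emph{Step 3: attaching rational curves.} By \eqref{TR}, attaching a curve $R$ at its $k+1$ marked points changes neither $H^0$ nor $H^1$ of $T$. So on a curve obtained from $C_0$ by such attachments, each point $x$ defines an element
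$$\tilde x=(f(x),\ \sigma\mapsto\sigma(x))\in\widetilde G.$$
If $R$ is attached at a block $\beta$ on $C_0$ and at a transverse point $x$, then the point $y\in R$ defines $\gamma(\beta,y)\tilde x$. Indeed, the unique extension of $\sigma$ to $R$ is the variation of $y\mapsto\Lambda(y)f(x)$.

Fix a generic $p\in C_0$ and generic blocks $\beta_1,\beta_2,\dots$ on $C_0$. Put $Z_0=\{\tilde p\}$, and let $Z_j$ be the closure of $\bigcup_y\gamma(\beta_j,y)Z_{j-1}$. These sets are irreducible and increasing. By Step 2 they increase strictly until $Z_j=\widetilde G$. The point $f(p)$ is transverse to each $\beta_j$, so the generic point of $Z_{j-1}$ is too. Therefore, by attaching successively one curve $R$ at each of these finitely many blocks, we can realize any element of a dense open subset of $\widetilde G$ as $\tilde x$, with $x$ a smooth point of the last curve. We can do this for several elements at once, using disjoint sets of points on $C_0$.

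\medskip
\emph{Step 4: attaching an elliptic curve.} Take a large integer $m\equiv g-g'\pmod k$. Then $\rho-\rho'\equiv mr^2\equiv-mrs\pmod k$, so
$$e=(\rho-\rho'+mrs)/k$$
is an integer. For large $m$ we have $e\ge k$ and $mr-e>r$. By \ref{FM} there is a map $Y\to G$ of degree $e$ whose tautological quotient is generic and whose tautological subbundle is semistable. Choose distinct points $q_1,\dots,q_m\in Y$, with sum $\Gamma$. Then $H^1(T|_Y)=0$, and $T|_Y(-\Gamma)$ is semistable of degree $\rho-\rho'<0$. We get a surjection
\begin{equation}\label{onto}
\bigoplus T_{q_i}\to H^1(T|_Y(-\Gamma))\cong\C^{\rho'-\rho}.
\end{equation}

Translate $Y\to G$ by a generic element of $PGL(V)$, and choose generic $\lambda_i\in\Hom(H,T_{q_i})$. This gives $m$ points of $\widetilde G$, each of them generic. By Step 3 they are realized by points $x_1,\dots,x_m$ of a curve $C_1\supset C_0$. Glue $Y$ to $C_1$ by identifying $q_i$ with $x_i$.

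The connecting map $H^0(T|_{C_1})\to H^1(T|_Y(-\Gamma))$ restricts on $H$ to the composite of $(\lambda_i)$ with \eqref{onto}. It is onto, because the $\lambda_i$ are generic and $\dim H=\rho'\ge\rho'-\rho$. As $H^1(T|_{C_1})=0$, we get $H^1(T)=0$ on $C_1\cup Y$.

Apply \ref{glue} to each attached component in turn. It shows that the tautological quotient on $C_1\cup Y$ has $V$ as its space of sections and satisfies b). We have just proved a), and c) holds because the bundle is stable on $C_0$ and semistable elsewhere. Each curve $R$ adds $k$ to the genus, so the genus is congruent to $g'+m\equiv g$ modulo $k$. The Brill-Noether number is $\rho'+ke-mrs=\rho$.
\end{proof}

We can now finish the proof of \ref{main}. For $k,l>r$, the least $g$ with $\rho\ge0$ has $0\le\rho<r^2$. Call the pair $(k,l)$ \emph{settled} if $(g,k,l)$ is good for this $g$. By \ref{moves}, it is then good for every $g$ with $\rho\ge0$.

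For fixed $k$, there are finitely many possibilities for $\rho<r^2$ and for $g$ modulo $k$. By \ref{class} and the last operation of \ref{moves}, the pair $(k,l)$ is therefore settled for all large $l$. Choose $l_0>r$ such that $(k,l)$ is settled whenever $r<k\le r+r^2$ and $l\ge l_0$.

Combined with Serre duality, the last operation of \ref{moves} takes $(g,k,l)$ to $(g+l,k+r^2,l)$ and preserves $\rho$. So all pairs with $k>r$ and $l\ge l_0$ are settled. By symmetry, so are all pairs with $l>r$ and $k\ge l_0$. Only finitely many pairs remain, and each of them satisfies $(**)$ when $g$ is large. Thus there is a $g_0(r)$ such that all triples with $g\ge g_0(r)$, $k,l>r$ and $\rho\ge0$ are good. The theorem follows from \ref{smooth}.

\end{document}
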